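# A finitely presented counterexample to Vershik's conjecture on amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vershik conjectured that the graded algebra associated with a finitely generated amenable group has subexponential growth. We disprove this over every field. Our counterexample is finitely presented, residually nilpotent and elementary amenable, and its $n$-th lower central quotient has rank at least $2^{\lfloor n/6\rfloor}$. We also show that among $d$-generated amenable groups the supremum of the graded growth rate is $d$, the rate of the free group. Finally, we construct a finitely generated simple amenable Lie algebra of exponential growth. This answers Bartholdi's question whether amenable and subexponentially amenable Lie algebras differ.

## 1. Introduction

Let $G$ be a finitely generated group, $\Bbbk$ a field, and $\varpi$ the augmentation ideal of $\Bbbk G$. Put
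$$a_n(G,\Bbbk)=\dim\varpi^n/\varpi^{n+1}.$$
Vershik [20, p. 326] conjectured that these numbers grow subexponentially when $G$ is amenable. An equivalent form concerns the Lie algebra of the dimension series or, in characteristic zero, the ranks of the lower central quotients $\gamma_nG/\gamma_{n+1}G$. The problem appears as [4, Problem 4.1(1)] and [9, Question 14.1], and it motivates Bartholdi's recent theory of amenable Lie algebras [1].

**Previous results.** The conjecture holds for groups of subexponential word growth, by an inequality of Grigorchuk, and for solvable groups, by work of Petrogradsky; see [4, §§2 and 4]. Ershov [8] proved that Golod–Shafarevich groups, the standard source of exponentially growing $a_n$, are not amenable.

Bell and Greenfeld [6] disproved the analogous statement for augmented associative algebras. Bartholdi [1] proved that $\operatorname{gr}\Bbbk G$ is amenable when $G$ is, and constructed an amenable Lie algebra of exponential growth. Neither construction gives a group. A proof of the conjecture was announced in the 2006 preprint [2, Theorem 1.6], but the later papers [9, 6, 1] treat it as open.

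**Results.** Let $\ell_n(G,\Bbbk)$ be the dimension of the span of $\{g-1:g\in\gamma_nG\}$ in $\varpi^n/\varpi^{n+1}$. Write $D_n=G\cap(1+\varpi^n)$. Then $\ell_n$ is a lower bound for each of
$$a_n(G,\Bbbk),\qquad \dim\big((\gamma_nG/\gamma_{n+1}G)\otimes\Bbbk\big),\qquad \dim\big((D_n/D_{n+1})\otimes\Bbbk\big).$$
So exponential growth of $\ell_n$ refutes all these forms of the conjecture.

**Theorem A.** *There is a finitely presented group $\Gamma=S\rtimes\mathbb Z^2$, with $S$ locally nilpotent, such that*
$$\ell_n(\Gamma,\Bbbk)\ge 2^{\lfloor n/6\rfloor}\qquad\text{for every } n\ge1 \text{ and every field } \Bbbk .$$
*The group $\Gamma$ is elementary amenable, residually nilpotent and residually finite. It is not virtually solvable.*

Without finite presentability there is a much shorter construction, which gives the optimal rate.

**Theorem B.** *Let $d\ge2$ and $1<\lambda<d$. There is a $d$-generated, residually torsion-free nilpotent, (locally nilpotent)-by-$\mathbb Z$ group $G$ with $\ell_n(G,\Bbbk)\ge\lambda^n$ for all large $n$ and all fields $\Bbbk$. In contrast, a $d$-generated group with $\lim a_n^{1/n}\ge d$ is free of rank $d$.*

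Bartholdi [1] also asks whether the class $\mathsf{AL}$ of amenable Lie algebras is larger than the class $\mathsf{SL}$. The latter is generated from Lie algebras of subexponential growth by subalgebras, quotients, extensions and directed unions.

**Theorem C.** *Over every field there is a finitely generated simple amenable Lie algebra of exponential growth. Consequently $\mathsf{SL}\neq\mathsf{AL}$.*

**Method for Theorem A.** In §3 we use finitely many quadratic rules to define a functor $V\mapsto J(V)$ from abelian groups to graded rings. The ring $J(V)$ is nilpotent whenever $V$ is finitely generated, but $J(\mathbb Z[u])$ has exponential growth for a natural weight. In §4 we attach a Steinberg-type group to such a ring. In §5 we take for $V$ a module over $\mathbb Z^2$ for which the relations of this group follow from finitely many orbits of relations.

The rules simulate themselves, by the fixed-point method of Durand, Romashchenko and Shen [7]. Self-simulating word relations and Steinberg groups were recently combined in [17] to construct an infinite finitely presented periodic group. That group has property (T). The new ingredient that gives amenability here is the functor $J$, whose rules force large but sparse sets of alternating variables. We also adapt arguments of Krstić–McCool [14] and Baumslag [5], and prove the versions we need.

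We write ${}^gh=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$, so that
$$[gh,k]={}^g[h,k]\,[g,k],\qquad [g,hk]=[g,h]\,{}^h[g,k].\tag{1}$$

## 2. Proof of Theorem B

Monomial algebras with a large locally nilpotent ideal appear in [6, §6.2], and related groups appear in [16]. To pass from such an algebra to a group, we need a basis of $\mathbb Z[t^{\pm1}]$ adapted to the $(t-1)$-adic filtration. Put
$$e_i=t^{-\lfloor i/2\rfloor}(t-1)^i\qquad(i\ge0).$$
The elements $e_0,\dots,e_i$ have the same span as the $t^j$ with $-\lfloor i/2\rfloor\le j\le\lceil i/2\rceil$. So the $e_i$ form a basis. Since $e_i\equiv(t-1)^i \bmod (t-1)^{i+1}$, the $e_i$ with $i\ge n$ span the ideal generated by $(t-1)^n$.

Choose $0<\delta<1/2$ with $d^{1-\delta}>\lambda$, and positive integers $p_k$ with $\sum_{k\ge1}k/p_k\le\delta$. The ring $\mathbb Z\langle t^{\pm1},y_1,\dots,y_{d-1}\rangle$ has the basis
$$e_{i_0}y_{\mu_1}e_{i_1}\cdots y_{\mu_m}e_{i_m},$$
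which we index by the words $x^{i_0}y_{\mu_1}x^{i_1}\cdots y_{\mu_m}x^{i_m}$ in $d$ letters. Call a word *bad* if, for some $k$, there are $4p_k$ consecutive terms less than $k$ among its interior exponents $i_1,\dots,i_{m-1}$. Call it *good* otherwise. Multiplication does not alter existing interior exponents, so the bad basis elements span an ideal. Let $A$ be the quotient ring.

**The ideal $\mathfrak y=(y_1,\dots,y_{d-1})$ of $A$ is locally nilpotent.** Take finitely many basis elements in $\mathfrak y$. Choose $k$ larger than their interior exponents, and so large that the product of any last factor $e_i$ with any first factor $e_j$ lies in the span of $e_0,\dots,e_{k-1}$. A product of $4p_k+1$ of these elements is then a combination of bad basis elements.

Thus $1+\mathfrak y$ is a locally nilpotent group, and
$$G=\langle t,1+y_1,\dots,1+y_{d-1}\rangle\le A^\times$$
is (locally nilpotent)-by-$\mathbb Z$.

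Let $F_n\le A$ be spanned by the basis elements indexed by words of length at least $n$. This is a separated multiplicative filtration. Its graded ring is the monomial ring with the good words as a $\mathbb Z$-basis. Since $G\subset1+F_1$, the group $G$ is residually torsion-free nilpotent.

**Growth.** The standard Lie bracketing of a Lyndon word $w$ equals $w$ plus a combination of lexicographically larger words [18, Theorem 5.1]. Hence the bracketings of the good Lyndon words of length $n$ are independent in $\Bbbk\otimes F_n/F_{n+1}$. Each is the image of $g-1$ for the corresponding group commutator $g\in\gamma_nG$. So $\ell_n(G,\Bbbk)$ is at least the number of these words.

Consider the words of length $n$ with the letter $x$ at each position in
$$[1,n]\cap\bigcup_{j,k\ge1}[jp_k,\,jp_k+k).$$
At most $\delta n$ positions are prescribed, so there are at least $d^{(1-\delta)n}$ such words. Every factor of length $2p_k$ of such a word contains $x^k$. Therefore every factor of length $4p_k$ of a cyclic shift contains $x^k$, and all cyclic shifts are good. At most $2d^{n/2}$ words are proper powers, and each other word has a cyclic shift which is Lyndon. Thus
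$$\ell_n(G,\Bbbk)\ge\frac{d^{(1-\delta)n}-2d^{n/2}}{n}\ge\lambda^n\qquad\text{for large } n.$$

Finally, for any $d$-generated group the sequence $a_n$ is submultiplicative and $a_n\le d^n$. If $\lim a_n^{1/n}\ge d$, then $a_n=d^n$ for all $n$. A surjection from the free group of rank $d$ then induces an isomorphism of group algebras modulo every power of the augmentation ideal. By the Magnus embedding, this surjection is injective. ∎

## 3. A quadratic ring functor

### 3.1. Rules

Let $Y$ be a finite alphabet. A *rule* is a quintuple $(\tau,a,b,c,d)$, where $a,b,c,d\in Y$ and $\tau$ is one of the four types below. We call $ab$ its left side and $cd$ its right side.

Given a set $\mathcal R$ of rules and an abelian group $V$, let $J(V)$ be the nonunital associative ring generated by symbols $a(v)$, for $a\in Y$ and $v\in V$. The symbols are additive in $v$, and each rule imposes the following relations for all $v,v'\in V$.

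| type | relation |
|---|---|
| move | $a(v)b(v')=c(v)d(v')$ |
| swap | $a(v)b(v')=c(v')d(v)$ |
| zero | $a(v)b(v')=0$ |
| link | $a(v)b(v)=0$ |

The right side of a zero or link rule plays no role. When it is not specified, we take it equal to the left side.

The ring $J(V)=\bigoplus_{m\ge1}J_m(V)$ is graded by word length, which we call *degree*. It is quadratic, it has $J_1(V)=V^Y$, and it is functorial in $V$.

Put $R_n=\mathbb Z[u]/(u^n)$. The rings $J(\mathbb Z[u])$ and $J(R_n)$ have a second grading, by *weight*, in which $a(u^e)$ has weight $e+1$. Indeed, the relations of a link rule are spanned by the homogeneous elements $a(u^i)b(u^i)$ and $a(u^i)b(u^j)+a(u^j)b(u^i)$. A *monomial* is a product of elements $a(u^e)$.

**Proposition 3.1.** *There are a finite alphabet $Y$ and a set of rules $\mathcal R$ such that:*

*(a) $J(V)$ is nilpotent for every finitely generated abelian group $V$;*

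*(b) for every $n\ge1$ there are $2^{\lfloor n/6\rfloor}$ monomials of weight $n$ and degree $\lceil n/3\rceil$ which are linearly independent in $\Bbbk\otimes J(R_n)$ for every field $\Bbbk$.*

The proof occupies the rest of this section.

A *derivation* is a sequence of applications of move and swap rules to a word, in either direction. Place a distinct *token* on each letter. A move leaves the tokens in place, and a swap exchanges the two tokens involved.

A word is *null* if some derivation leads to a word containing the left side of a zero rule. Two tokens are *linked* if some derivation brings them onto the left side of a link rule. A *cluster* is a connected component of the graph of linked tokens. Derivations are reversible, so they preserve nullity and clusters.

For $w=a_1\cdots a_m$ write $w(v_1,\dots,v_m)=a_1(v_1)\cdots a_m(v_m)$.

**Lemma 3.2.** *Let $V$ be generated by $r\ge1$ elements. If $w$ is null or has a cluster of more than $r$ tokens, then $w(v_1,\dots,v_m)=0$ for all $v_i\in V$.*

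*Proof.* The null case is clear. The function $w(\cdot)$ is multi-additive and vanishes when two linked variables agree. It is therefore skew-symmetric in every linked pair, and hence in all the variables of a cluster. So it vanishes when any two variables of a cluster agree. Now expand each $v_i$ in the $r$ generators. ∎

### 3.2. The rules attached to a program

Fix $N\ge1$, and put $Y=\{0,1\}^N$, $L=N+1$ and $\Sigma=\{0,1\}^2$. Write $\alpha=(\alpha^0,\alpha^1)$ for $\alpha\in\Sigma$. A *memory* $x\in\Sigma^N$ thus has two *tracks* $x^0,x^1\in Y$.

A *program* is a finite acyclic directed graph with two sinks $\top,\bot$ and the following data.

- Each other node $z$ has an address $i(z)\in\{1,\dots,N\}$, and a successor $z\cdot(\alpha,\beta)$ for every $\alpha,\beta\in\Sigma$.
- There is a specified node $z_{\tau,s,s'}$ for each type $\tau$ and all $s,s'\in\{0,1\}$.

The *run* on memories $x,y$ passes repeatedly from $z$ to $z\cdot(x_{i(z)},y_{i(z)})$ until it reaches a sink. The program *recognizes* a set of rules $\mathcal R$ if
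$$\text{the run on } x,y \text{ from } z_{\tau,s,s'} \text{ ends at }\top\iff(\tau,x^s,y^{s'},x^{1-s},y^{1-s'})\in\mathcal R.\tag{2}$$

We now attach rules to an arbitrary program. The *states* are
$$\mathsf i_s,\qquad \mathsf l_s(z,\alpha),\qquad \mathsf r_s(z,\alpha),$$
where $s\in\{0,1\}$, $z$ is a node, and $\alpha\in\Sigma\cup\{*\}$. The states $\mathsf i_s$ are called *idle*. We use two kinds of letters:

- *heads* $\langle q,i\rangle$, with $q$ a state and $0\le i\le N$;
- *cells* $(\alpha,i,\pm)$, with $\alpha\in\Sigma$ and $1\le i\le N$.

The cells $(\alpha,1,+)$ are called *flagged*. Assume that heads and cells are encoded injectively as elements of $Y$, with first bit $1$ exactly for the flagged cells. The other elements of $Y$ are called *junk*.

A *block* is a word of length $L$ of the form
$$(x_1,1,-)\cdots(x_i,i,-)\;\langle q,i\rangle\;(x_{i+1},i+1,+)\cdots(x_N,N,+).$$
It has state $q$ and memory $x$. Its *value* is the letter $x^s\in Y$, where $s$ is the subscript of $q$. We write $q\,|\,q'$ for the pair $\langle q,N\rangle\langle q',0\rangle$, in which two heads meet at a block boundary.

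The rules are as follows, for all values of the parameters.

- **R1** (zero). Every pair in $Y^2$ which is not a factor of a concatenation of blocks.
- **R2** (swap). $\langle q,i-1\rangle(\alpha,i,+)\leftrightarrow(\alpha,i,-)\langle q,i\rangle$.
- **R3** (move). $\langle\mathsf i_s,i-1\rangle(\alpha,i,+)\leftrightarrow\langle\mathsf i_s,i-1\rangle(\beta,i,+)$, if $\alpha^s=\beta^s$.
- **R4** (move). $\langle\mathsf e_s(z,*),i-1\rangle(\alpha,i,+)\leftrightarrow\langle\mathsf e_s(z,\alpha),i-1\rangle(\alpha,i,+)$, if $\mathsf e\in\{\mathsf l,\mathsf r\}$, $z$ is not a sink, and $i=i(z)$.
- **R5** (zero). $q\,|\,q'$, if exactly one of the conditions "$q$ is an $\mathsf l$-state" and "$q'$ is an $\mathsf r$-state" holds, or if both hold and the two nodes differ.
- **R6** (move). $\mathsf l_s(z,\alpha)\,|\,\mathsf r_{s'}(z,\beta)\leftrightarrow\mathsf l_s(z',*)\,|\,\mathsf r_{s'}(z',*)$, if $z$ is not a sink, $\alpha,\beta\in\Sigma$, and $z'=z\cdot(\alpha,\beta)$.
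- **R7**. The move $\mathsf l_s(\top,\alpha)\,|\,\mathsf r_{s'}(\top,\beta)\leftrightarrow\mathsf i_s\,|\,\mathsf i_{s'}$, and the zero rule $\mathsf l_s(\bot,\alpha)\,|\,\mathsf r_{s'}(\bot,\beta)$, for $\alpha,\beta\in\Sigma\cup\{*\}$.
- **R8** (type $\tau$). For $z=z_{\tau,s,s'}$, the rule with left side $\mathsf l_s(z,*)\,|\,\mathsf r_{s'}(z,*)$ and right side $\mathsf l_{1-s}(z,*)\,|\,\mathsf r_{1-s'}(z,*)$.
- **R9** (link). $\langle\mathsf i_s,0\rangle(\alpha,1,+)$, if $\alpha^s=1$.

By R2, a head slides freely through its block and carries its token with it. By R3, an idle block can overwrite the track which is not its value. Rules R4–R7 run the program on two adjacent blocks. Rule R8 will simulate a rule on their values, and R9 will make clusters grow.

**Lemma 3.3.** *For some $N$ there are a program and an encoding such that the program recognizes its own set of rules R1–R9.*

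*Proof.* Consider deterministic Turing machines $M$ with one binary work tape, sixteen initial states indexed by $(\tau,s,s')$, and a read-only input $(x_1,y_1)\cdots(x_N,y_N)$ between endmarkers.

Put $m=\lfloor\sqrt N\rfloor$ and define a program $\Pi(M,N)$ as follows. A non-sink node consists of a machine state, the two head positions, $m$ bits of work tape, and an $m$-bit clock. Its address is the position of the input head. On an endmarker we use address $1$ and ignore the symbols read. The successor performs one step of $M$ and increments the clock. Acceptance leads to $\top$. Rejection, or overflow of the tape or the clock, leads to $\bot$. The clock makes the graph acyclic. The nodes $z_{\tau,s,s'}$ are the initial configurations.

Encode heads and cells by the flag bit, followed by their entries in fixed-width binary fields, followed by zeros. For fixed $M$ the fields occupy $O(\sqrt N)$ bits, so the encoding fits into $Y$ for large $N$. Let $\mathcal R(M,N)$ be the resulting set of rules, or the empty set if the encoding does not fit.

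There is a single algorithm which, given a description of $M$, a triple $(\tau,s,s')$ and the input, decides whether
$$(\tau,x^s,y^{s'},x^{1-s},y^{1-s'})\in\mathcal R(M,N).$$
It counts $N$, computes the field boundaries, and tests R1–R9. These tests consist of range checks, bitwise comparisons of fields, checks of binary increments, and the check of one transition of $M$. They use the table of $M$ and a bounded number of pointers. So for fixed $M$ the algorithm uses space $O(\log N)$.

By Kleene's recursion theorem, in its self-printing form [19, §6.1], there is a machine $M$ which first writes its own description and then runs this algorithm. The cost of the first phase does not depend on $N$. Hence $M$ halts in space $O(\log N)$, and therefore in time polynomial in $N$. For large $N$ no run from an initial configuration overflows. Then $\Pi(M,N)$ recognizes $\mathcal R(M,N)$. ∎

Fix such a program and its set of rules $\mathcal R$. From now on we use only (2) and the list R1–R9.

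### 3.3. Proof of Proposition 3.1(a)

A *couple* is a pair of consecutive blocks with states $\mathsf l_s(z,\alpha)$ and $\mathsf r_{s'}(z,\beta)$. Let $x,y$ be their memories. If $z$ is a sink, the *verdict* of the couple is $z$. Otherwise replace $\alpha$ by $x_{i(z)}$ if $\alpha=*$, and $\beta$ by $y_{i(z)}$ if $\beta=*$. The verdict is then the end of the run on $x,y$ from $z\cdot(\alpha,\beta)$. When both entries are $*$, this is just the end of the run from $z$.

Rules R2, R4 and R6 preserve the verdict, in both directions. Using them, we can bring any couple to one whose node is its verdict and whose heads meet. This changes neither the memories, nor the subscripts, nor the tokens on the heads.

A *representative* of a word $a_1\cdots a_m$ is a concatenation of idle blocks with values $a_1,\dots,a_m$. We match the tokens of the word with the tokens on the heads of the representative.

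**Lemma 3.4.** *Let $\hat w$ represent $w$. Every derivation from $w$ to $w'$ lifts to a derivation from $\hat w$ to a representative of $w'$, respecting the matching of tokens. If $w$ is null, so is $\hat w$. Linked tokens of $w$ give linked head tokens of $\hat w$.*

*Proof.* Let $(\tau,a,b,c,d)\in\mathcal R$. Suppose two consecutive blocks have values $a,b$ and states $\mathsf i_s,\mathsf i_{s'}$. Use R2 and R3 to write $c,d$ on their other tracks. By (2), the run from $z=z_{\tau,s,s'}$ ends at $\top$. So for any bits $r,r'$ there is a derivation, leaving these memories unchanged, from $\mathsf l_r(z,*)\,|\,\mathsf r_{r'}(z,*)$ to $\mathsf i_r\,|\,\mathsf i_{r'}$.

Perform this derivation backwards with $(r,r')=(s,s')$. The two heads now form the left side of a rule R8 of type $\tau$. This is what is needed when $\tau$ is zero or link. When $\tau$ is move or swap, apply R8 and perform the derivation forwards with $(r,r')=(1-s,1-s')$. The values are now $c,d$, and the head tokens have been exchanged exactly when $\tau$ is swap.

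An application from right to left is lifted in the same way, with the roles of the tracks exchanged. All three assertions follow. ∎

**Lemma 3.5.** *Every non-null word of length at least $(m+4)L$ has a derivation to a word containing $m$ consecutive idle blocks.*

*Proof.* The pairs allowed by R1 force the word to be a factor of a concatenation of blocks. So it contains $m+2$ consecutive complete blocks. Adjacent heads can be brought together by R2. By R5, after we discard at most the first and the last block, these blocks split into idle blocks and couples. Bring each couple to its verdict. The verdict is not $\bot$, because the word is not null. So R7 makes both blocks idle. ∎

We claim that for each $r\ge1$ there is $m_r$ with the following property:

> Every non-null word of length at least $m_r$ has a derivation to a word in which the token of some flagged letter lies in a cluster of size at least $r$.

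For $r=1$, find a block and slide its head to the left end.

For the inductive step, put $m_{r+1}=(m_r+4)L$. Lemma 3.5 produces a factor representing a word $w$ of length $m_r$. By Lemma 3.4, $w$ is not null. Apply the inductive hypothesis to $w$ and lift the derivation. We obtain an idle block whose value is flagged and whose head token lies in a cluster containing at least $r$ head tokens.

Slide this head to the left end of its block. The first bit of the value is $1$, so R9 links the head token to the token of the first cell. That cell is flagged, and its cluster has at least $r+1$ tokens. This proves the claim.

By Lemma 3.2, if $V$ is generated by $r$ elements then $J_m(V)=0$ for $m\ge m_{r+1}$. ∎

### 3.4. Proof of Proposition 3.1(b)

Call a word *valid* if it is a concatenation of idle blocks and couples with verdict $\top$. Let $\nu(w)$ be the word of values of its blocks. Inspection of the rules gives three facts.

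- The zero rules in R1, R5 and R7 do not apply to a valid word.
- Rules R2, R3, R4, R6 and the move in R7, applied in either direction, preserve validity and $\nu$. Each head and each cell keeps its token.
- Suppose a rule R8 of type $\tau$ applies to a valid word $w$. The verdict is $\top$, so by (2) a rule of type $\tau$ applies to the two corresponding letters of $\nu(w)$. If $\tau$ is move or swap, in either direction, then the new word is valid and $\nu$ changes by that rule.

The *level* of a positive integer $p$ is the largest $r$ with $L^r\mid p$. Let $\mathcal G$ be the graph on $\{0,1,2,\dots\}$ with edges
$$\{\,jL^{r+1},\ (jL+1)L^r\,\}\qquad(r\ge0,\ j\equiv1\bmod L).$$
Each edge joins consecutive levels. Each vertex has at most one neighbour of higher level and at most one of lower level. So the vertices of a component have distinct levels. The vertex $0$ is isolated, and multiplication by $L$ takes edges to edges.

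We number positions and blocks from $0$.

**Lemma 3.6.** *For every $k\ge0$ there is a set $W_k$ of junk-free words of length $L^k$, and for each $w\in W_k$ a bijective assignment of names $0,\dots,L^k-1$ to its positions, such that:*

1. *no zero rule applies to a word of $W_k$;*
2. *moves and swaps, in either direction, preserve $W_k$, and names move like tokens;*
3. *if a link rule applies, the two names are adjacent in $\mathcal G$;*
4. *a flagged letter at position $p$ has name $p$, and $p\equiv1\bmod L$;*
5. *in some word of $W_k$, every position $p$ has name $p$.*

*Proof.* Let $W_0$ consist of one head. Let $W_{k+1}$ be the set of valid words $w$ with $\nu(w)\in W_k$. Give cell $i$ of block $j$ the name $jL+i$. Give the head of block $j$ the name $Lp$, where $p$ is the name of position $j$ in $\nu(w)$.

The three facts above and induction give properties 1 and 2, and property 3 for the rules R8. If R9 applies in block $j$, then letter $j$ of $\nu(w)$ is flagged. By property 4 for $W_k$, we have $j\equiv1\bmod L$, and the two names are $jL$ and $jL+1$. These are adjacent in $\mathcal G$.

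A flagged cell in block $j$ has position and name $jL+1$, which gives property 4. For property 5, take a representative of the corresponding word of $W_k$, with each head at the left end of its block. ∎

Let $V=\mathbb Z[u]$. Let $C$ range over the nonempty intersections of components of $\mathcal G$ with $[0,L^k)$. Define
$$\Phi\colon J_{L^k}(V)\longrightarrow\bigotimes_C\textstyle\bigwedge^{|C|}V$$
as follows. If $w\notin W_k$, send $w(v_0,v_1,\dots)$ to $0$. If $w\in W_k$, take in the factor $C$ the wedge product of those $v_p$ whose names lie in $C$, in increasing order of names. Properties 1–3 show that $\Phi$ respects every defining relation.

Given $n$, put $m=\lceil n/3\rceil$ and choose $k$ with $L^k\ge m$. Take $w\in W_k$ as in property 5, and label its first $m$ positions as follows.

- A positive position of level $0$ receives $1$ or $u$, chosen freely.
- A position of level $r\ge1$ receives $u^{r+1}$.
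- Position $0$ receives the power of $u$ which makes the total weight equal to $n$.

The last choice is possible because the positions $1,\dots,m-1$ have total weight at most
$$2(m-1)+\sum_{r\ge1}\frac{m-1}{L^r}\le3(m-1)<n.$$
There are $m-\lceil m/L\rceil\ge\lfloor m/2\rfloor\ge\lfloor n/6\rfloor$ free choices.

Label the remaining positions of $w$ in one fixed way, following the first two prescriptions. Multiply each of our monomials on the right by this fixed suffix, and apply $\Phi$. The levels within each $C$ are distinct, so the labels within each $C$ are distinct powers of $u$. The free choices can be read off from the result. We therefore obtain distinct elements of the standard basis of $\bigotimes_C\bigwedge^{|C|}V$, up to sign.

Hence our monomials are independent in $\Bbbk\otimes J(V)$ for every field $\Bbbk$. They involve only powers $u^e$ with $e<n$. The additive map $R_n\to V$ given by $u^e\mapsto u^e$ induces a map $J(R_n)\to J(V)$, so they are independent in $\Bbbk\otimes J(R_n)$ too. ∎

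## 4. A graded Steinberg group

Let $I=\mathbb Z/3\times\{1,\dots,5\}$. The first coordinate of $i\in I$ is its *colour* $|i|$. Each colour contains an index outside any four given indices.

Let $J=\bigoplus_{m\ge1}J_m$ be a graded ring generated by $J_1$, and put
$$J_{ij}=\bigoplus_{m\equiv|j|-|i|\ (\mathrm{mod}\ 3)}J_m .$$
Define $\operatorname{St}(J)$ by generators $x_{ij}(a)$, for $i\ne j$ and $a\in J_{ij}$, and relations

- **S1.** $x_{ij}(a+b)=x_{ij}(a)x_{ij}(b)$;
- **S2.** $[x_{ij}(a),x_{kl}(b)]=1$ if $j\ne k$ and $i\ne l$;
- **S3.** $[x_{ik}(a),x_{kj}(b)]=x_{ij}(ab)$ if $i,j,k$ are distinct.

We call the generators *root elements*. The group is functorial in $J$. By S3 it is generated by the root elements of degree one. It has a matrix representation $x_{ij}(a)\mapsto1+ae_{ij}$.

The colours ensure that opposite root elements $x_{ij}(a)$ and $x_{ji}(b)$ never both have degree one. This is used in the next lemma.

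**Lemma 4.1.** *If $J$ is nilpotent, so is $\operatorname{St}(J)$.*

*Proof.* All ring elements in this proof are homogeneous. Let $S_M$ be the quotient of $\operatorname{St}(J)$ in which we kill the $x_{ij}(a)$ with $\deg a>M$ and the $[x_{ij}(a),x_{ji}(b)]$ with $\deg a+\deg b>M$. Then $S_0=1$, and $S_M=\operatorname{St}(J)$ for large $M$. It suffices to show that $S_M\to S_{M-1}$ has central kernel.

In $S_M$, any two root elements of total degree greater than $M$ commute. In particular, those of degree $M$ are central. It remains to treat
$$h=[x_{ij}(a),x_{ji}(b)],\qquad \deg a+\deg b=M.$$

*Step 1: $h$ commutes with $x_{kl}(c)$ whenever $\{k,l\}\ne\{i,j\}$.*

If the two sets are disjoint, this follows from S2. For $l\notin\{i,j\}$, conjugation by $x_{ij}(a)$ and $x_{ji}(b)$ acts on the products $x_{il}(c)x_{jl}(c')$ as the corresponding $2\times2$ elementary matrices act on the column with entries $c,c'$. The commutator of these matrices is the identity modulo degrees at least $M$. So $h$ changes the column only in degrees greater than $M$, and these changes are trivial in $S_M$. The same argument applies to the rows $x_{ki}(c)x_{kj}(c')$.

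*Step 2: $h$ is central.*

Here $3\mid M$. After replacing $h$ by its inverse if necessary, we may assume $\deg b\ge2$. We must show that $x=x_{ij}(a)$ commutes with $x_{ji}(b)$ modulo the centre, so by S1 we may assume $b=b'b''$. Choose $k\notin\{i,j\}$ of the appropriate colour, and put
$$p=x_{jk}(b'),\quad q=x_{ki}(b''),\quad p'=x_{ik}(ab'),\quad q'=x_{kj}(-b''a).$$
Then $y=[p,q]$ equals $x_{ji}(b)$. Also ${}^xp=p'p$ and ${}^xq=qq'$.

Step 1 applies to $h_1=[p,q']$ and $h_2=[p',q]$, whose index sets are $\{j,k\}$ and $\{i,k\}$. Moreover, $p'$ commutes with $y$ and $q'$ for reasons of degree. By (1),
$${}^xy=[p'p,qq']={}^{p'}\!\big(y\cdot{}^qh_1\big)\cdot h_2\cdot{}^q[p',q']=yh_1h_2 .$$
By Step 1, $h_1$ and $h_2$ commute with all $x_{ij}(c)$ and $x_{ji}(c)$. Hence $h={}^xy\,y^{-1}=h_1h_2$, and $h$ commutes with these root elements too. Together with Step 1, this shows that $h$ is central. ∎

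Now suppose that $J$ is quadratic. That is, $J$ is the quotient of $\bigoplus_{m\ge1}P^{\otimes m}$ by the ideal generated by a subgroup $K\le P\otimes P$, where $P=J_1$.

Take the free product of copies $x_{ij}(P)$ of $P$, one for each pair with $|j|=|i|+1$, and impose:

- **P1.** The relations S2 between these generators.
- **P2.** For $|j|=|i|+2$, the element $c_{ij}(a,b)=[x_{ik}(a),x_{kj}(b)]$ does not depend on the index $k$ of colour $|i|+1$.

These relations imply that $c_{ij}(a,b)$ commutes with $x_{i'j'}(P)$ whenever $i'\ne j$ and $j'\ne i$: choose $k\ne i',j'$. In particular it commutes with all $x_{ik}(P)$ and $x_{kj}(P)$. By (1), $c_{ij}$ is therefore biadditive and defines a homomorphism on $P\otimes P$. Impose finally:

- **P3.** $c_{ij}(K)=1$.

**Lemma 4.2.** *The group $G$ defined by P1–P3 is naturally isomorphic to $\operatorname{St}(J)$.*

*Proof.* The relations P1–P3 hold in $\operatorname{St}(J)$, so $G$ maps onto $\operatorname{St}(J)$. To obtain the inverse map, we construct homomorphisms $x_{ij}\colon J_m\to G$, for $i\neq j$ and $m\equiv|j|-|i|$, by induction on $m$. The inductive statement is that S2 holds for all root elements of degree at most $m$, and that S3 holds in total degree at most $m$. For $m=1$ this is P1.

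Let $m\ge2$ and $a_1,\dots,a_m\in P$. For $0<s<m$ and $k\notin\{i,j\}$ of colour $|i|+s$, put
$$C(s,k)=[x_{ik}(a_1\cdots a_s),\,x_{kj}(a_{s+1}\cdots a_m)].$$
We claim that this does not depend on $(s,k)$. For $m=2$ this is P2.

Let $m\ge3$, and take two pairs $(s,k)$ and $(s',l)$ with $s<s'$ and $k\ne l$. Put
$$x=x_{ik}(a_1\cdots a_s),\quad y=x_{kl}(a_{s+1}\cdots a_{s'}),\quad z=x_{lj}(a_{s'+1}\cdots a_m).$$
By induction, $p=[x,y]$ and $q=[y,z]$ are root elements with indices $il$ and $kj$, and $[x,z]=[p,q]=[q,z]=1$. So ${}^xq=[py,z]=q[p,z]$, which gives
$$C(s,k)=[x,q]=[p,z]=C(s',l).$$
There are at least two values of $s$, and at least three values of $k$ for each. These equalities therefore connect all pairs $(s,k)$, proving the claim.

The common value commutes with every $x_{i'j'}(b)$ of degree less than $m$ with $i'\ne j$ and $j'\ne i$. To see this, choose $k\notin\{i,j,i',j'\}$. By (1), we obtain a homomorphism $P^{\otimes m}\to G$ which factors through every $J_s\otimes J_{m-s}$.

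This homomorphism factors through $J_m$. For $m=2$ that is P3. For $m\ge3$, every quadratic relation placed in $P^{\otimes m}$ already vanishes in $J_1\otimes J_{m-1}$ or in $J_{m-1}\otimes J_1$.

This defines $x_{ij}$ on $J_m$, and S3 holds by construction. We have already checked S2 when one of the two elements has smaller degree. When both have degree $m$, write one as a product of commutators, using an intermediate index outside the four indices involved. The other element commutes with both entries of each commutator. ∎

## 5. Proof of Theorem A

Let $J(\cdot)$ be the functor of Proposition 3.1, and write $S(V)=\operatorname{St}(J(V))$. Put
$$f=1-t+t^2,\qquad R=\mathbb Z[t^{\pm1},f^{-1}],\qquad Q=\langle t,f\rangle\le R^\times .$$
The group $Q\cong\mathbb Z^2$ acts on the additive group of $R$ by multiplication. By functoriality it acts on $J(R)$ and on $S(R)$. Define
$$\Gamma=S(R)\rtimes Q .$$
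Put $u=t-1$. Since $t$ and $f$ are congruent to $1$ modulo $u$, we have $R/u^nR=R_n$.

### 5.1. Amenability

Every finite subset of $S(R)$ lies in the image of $S(V)$ for some finitely generated subgroup $V\le R$. By Proposition 3.1(a) and Lemma 4.1, $S(V)$ is nilpotent. So $S(R)$ is locally nilpotent, and $\Gamma$ is elementary amenable.

### 5.2. Finite presentability

**Lemma 5.1.** *(a) The group $R^r\rtimes Q$ is finitely presented for every $r$.*

*(b) The module $R\otimes_{\mathbb Z}R$ is finitely generated over $\mathbb ZQ$ for the diagonal action.*

*Proof.* (a) This is Baumslag's argument [5]. Take generators $t,f,a_1,\dots,a_r$, write $a_{\mu,i}=t^ia_\mu t^{-i}$, and impose
$$[t,f]=1,\qquad {}^fa_\mu=a_{\mu,0}\,a_{\mu,1}^{-1}\,a_{\mu,2},\qquad [a_{\mu,0},a_{\nu,i}]=1\quad(|i|\le2).$$
Suppose that $a_{\mu,i}$ and $a_{\nu,j}$ commute for all $\mu,\nu$ whenever $|i-j|\le D$, where $D\ge2$. Conjugating $[a_{\mu,0},a_{\nu,D-1}]=1$ by $f$ gives
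$$[\,a_{\mu,0}a_{\mu,1}^{-1}a_{\mu,2},\ a_{\nu,D-1}a_{\nu,D}^{-1}a_{\nu,D+1}\,]=1.$$
All pairs among these six elements are known to commute, except $a_{\mu,0}$ and $a_{\nu,D+1}$. So that pair commutes too.

By induction the $a_{\mu,i}$ generate an abelian group $A$. Since ${}^fA\le A$, its normal closure is the ascending union $\bigcup_k f^{-k}Af^k$, which is abelian. As a $Q$-module this is a quotient of $\big(\mathbb ZQ/(f-1+t-t^2)\big)^r=R^r$. Hence the natural map from the presented group onto $R^r\rtimes Q$ is an isomorphism.

(b) Write $t_1=t\otimes1$ and $t_2=1\otimes t$. The image $\Lambda$ of $\mathbb ZQ$ in $R\otimes R$ is generated by $p=t_1t_2$, $F=f(t_1)f(t_2)$ and their inverses. We have $R\otimes R=\Lambda[t_1,t_2]$. With $s=t_1+t_2$,
$$F=s^2-(p+1)s+p^2-p+1 .$$
So $s$ is integral over $\Lambda$. Hence so are the roots $t_1,t_2$ of $X^2-sX+p$. ∎

Put $P=J_1(R)=R^Y$. By Lemma 5.1(a), the kernel of $(P*P)\rtimes Q\to(P\times P)\rtimes Q$ is the normal closure of a finite set. This has the following consequence.

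> (†) If $H\rtimes Q$ is finitely presented and $\alpha,\beta\colon P\to H$ are $Q$-equivariant homomorphisms, then imposing $[\alpha(P),\beta(P)]=1$ gives a finitely presented group.

We build $\Gamma$ using Lemma 4.2. Start with the semidirect product of the free product of the $x_{ij}(P)$ by $Q$. It is an amalgam of finitely many copies of $P\rtimes Q$ over $Q$, so it is finitely presented. By (†), it remains so after we impose P1.

Next let $|j|=|i|+2$, and let $k\ne l$ have colour $|i|+1$. By P1, the maps
$$\alpha(a)=x_{ik}(a)x_{il}(a),\qquad\beta(b)=x_{kj}(b)x_{lj}(-b)$$
are equivariant homomorphisms. The factors involving $k$ commute with those involving $l$, so
$$[\alpha(a),\beta(b)]=[x_{ik}(a),x_{kj}(b)]\,[x_{il}(a),x_{lj}(-b)].$$
Under P2 these commutators are trivial, by biadditivity. Conversely, their triviality for all $k\ne l$ implies P2: compare two values of $k$ using a third index $l$. By (†), imposing P2 preserves finite presentability.

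Finally, the relation group $K\le P\otimes P$ is a $\mathbb ZQ$-submodule. It is finitely generated, by Lemma 5.1(b) and because $\mathbb ZQ$ is noetherian. The homomorphisms $c_{ij}$ are equivariant, so P3 follows from finitely many relations. Thus $\Gamma$ is finitely presented.

### 5.3. Growth

Fix $n$ and $\Bbbk$. Let $B=\Bbbk\oplus(\Bbbk\otimes J(R_n))$, and let $B_r$ be its component of weight $r$. The group $\Gamma$ acts linearly on the space of columns $B^I$. Root elements act by elementary matrices, and $Q$ acts on each coordinate by ring automorphisms.

Every $q\in Q$ sends $a(u^e)$ to $a(qu^e)$, which equals $a(u^e)$ modulo higher weight. So all generators of $\Gamma$ act trivially on the successive quotients of the weight filtration. Hence
$$\varpi\cdot(B_{\ge r})^I\subseteq(B_{\ge r+1})^I .$$
Fix $j\in I$. Applying an element of $\varpi^n$ to the $j$-th unit column and summing the coordinates therefore defines a linear map
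$$\theta\colon\varpi^n/\varpi^{n+1}\longrightarrow B_{\ge n}/B_{\ge n+1}=B_n .$$

In $\Gamma$ we have $[t,x_{kl}(a(v))]=x_{kl}(a(uv))$. Thus $x_{kl}(a(u^e))\in\gamma_{e+1}\Gamma$. Let $b$ be a monomial of weight $n$, and let $i\neq j$ have the appropriate colour. By S3 and induction on the degree, $x_{ij}(b)\in\gamma_n\Gamma$. Moreover, $\theta(x_{ij}(b)-1)=b$. Proposition 3.1(b) now gives
$$\ell_n(\Gamma,\Bbbk)\ge\dim B_n\ge2^{\lfloor n/6\rfloor}.$$

### 5.4. The remaining properties

The quotient $\Gamma_n=S(R_n)\rtimes Q$ of $\Gamma$ is nilpotent. Indeed, $S(R_n)$ is nilpotent, and its abelianization is a quotient of a finite sum of copies of $R_n$, on which $Q$ acts unipotently. Hall's criterion [12] now applies: if $H\trianglelefteq G$, and both $H$ and $G/[H,H]$ are nilpotent, then $G$ is nilpotent.

The subgroups
$$V_e=(tf)^{-e}\{g\in\mathbb Z[t]:\deg g<4e\}\qquad(e\ge1)$$
increase and exhaust $R$. Each $V_e$ maps isomorphically onto $R_{4e}$. By functoriality, the composite
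$$S(V_e)\to S(R)\to S(R_{4e})$$
is an isomorphism. Every nontrivial element of $S(R)$ comes from some $S(V_e)$, so it survives in $\Gamma_{4e}$. Elements outside $S(R)$ survive in $Q$. Thus $\Gamma$ is residually nilpotent. Finitely generated nilpotent groups are residually finite, so $\Gamma$ is residually finite.

Finally, let $H\le\Gamma$ have finite index. For some $c\ge1$ it contains all $c$-th powers, and hence all $x_{ij}(ca)$. By S3, its $r$-th derived subgroup contains $x_{ij}(c^{2^r}b)$ for every monomial $b$ of degree $2^r$. By Proposition 3.1(b) over $\mathbb Q$, some such $b$ has infinite additive order. The corresponding root element is nontrivial in the matrix representation. So $H$ is not solvable. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem C

We use two results of [1].

- A Lie algebra $\mathfrak L$ is amenable if and only if, for every finite-dimensional $F\le\mathfrak L$ and every $\epsilon>0$, there is a finite-dimensional subspace $E\le U(\mathfrak L)$ with $\dim(E+FE)<(1+\epsilon)\dim E$ [1, Theorem 1.1 and Proposition 4.1].
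- Quotients of amenable Lie algebras are amenable [1, Theorem 4.4].

Our construction is a Lie analogue of the topological full groups proved amenable by Juschenko and Monod [13].

**A simple associative algebra.** Take a uniformly recurrent sequence $\omega\in\{0,1\}^{\mathbb Z}$ whose number of factors of length $n$ grows exponentially [10, 11]. Let $A$ be the algebra of operators on $\Bbbk^{(\mathbb Z)}$ generated by the shift $T$, its inverse, and the two coordinate projections onto $\{n:\omega_n=0\}$ and $\{n:\omega_n=1\}$. Its elements are finite sums $\sum f_iT^i$. Here each $f_i$ is diagonal, and its entry at $n$ depends only on a bounded window of $\omega$ around $n$.

The projections onto the occurrences of the different factors of length $n$ are linearly independent. Each is a product of $O(n)$ generators. So $A$ has exponential growth.

The algebra $A$ is simple (cf. [15]). Indeed, a nonzero ideal contains some $a=\sum f_iT^i$ with $f_0\ne0$. Since $\omega$ is uniformly recurrent and not periodic, its factors with any given period have bounded length. Let $p$ project onto the occurrences of a sufficiently long window around a point where $f_0\ne0$. Then $pap$ is a nonzero multiple of $p$. Finitely many shifts of the support of $p$ cover $\mathbb Z$, so the ideal contains $1$.

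**A simple Lie algebra.** Let $\mathfrak L\le M_3(A)$ be the Lie algebra generated by all $ae_{ij}$ with $a\in A$ and $i\ne j$. We have $[ae_{ik},be_{kj}]=abe_{ij}$ for distinct $i,j,k$. So $\mathfrak L$ is generated by the finitely many $ae_{ij}$ in which $a$ is one of the four generators of $A$, and $\mathfrak L$ is perfect. Choose a maximal proper ideal $\mathfrak M$. Then $\mathfrak S=\mathfrak L/\mathfrak M$ is finitely generated and simple.

The same identity shows that the sets $\{a:ae_{ij}\in\mathfrak M\}$, for $i\neq j$, all coincide and form a two-sided ideal of $A$. This ideal is proper, hence zero. So $Ae_{12}$ injects into $\mathfrak S$. If $a$ is a product of $r$ generators, then $ae_{12}$ is a bracket of length $r$. Therefore $\mathfrak S$ has exponential growth.

**Amenability.** View $\mathfrak L$ as acting on $(\Bbbk^3)^{(\mathbb Z)}$. Let $\mathfrak K$ be the subalgebra of elements preserving both summands given by $n<0$ and $n\ge0$.

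The algebra $\mathfrak K$ is locally finite-dimensional. To see this, take finitely many of its elements. They have no matrix entries across the cut at $0$, and this property depends only on a bounded window of $\omega$. That window recurs with bounded gaps. So the elements are simultaneously block diagonal with blocks of bounded size, and only finitely many different tuples of blocks occur. Hence they generate a finite-dimensional algebra.

Let $\mathfrak L_n$ be spanned by the brackets of length at most $n$ in the generators. Its elements have entries only within distance $n$ of the diagonal. Counting the entries across the cut gives
$$\dim\mathfrak L_n/(\mathfrak L_n\cap\mathfrak K)\le18n^2 .$$

Choose a basis of $\mathfrak L$ containing a basis of each $\mathfrak L_n$ and each $\mathfrak L_n\cap\mathfrak K$. Order it so that the elements outside $\mathfrak K$ come first. The *length* of a basis element is the least $n$ such that it lies in $\mathfrak L_n$.

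Let $M_n\le U(\mathfrak L)$ be spanned by the ordered monomials of total length at most $n$ in the basis elements outside $\mathfrak K$. The product $\prod_{n\ge1}(1-z^n)^{-18n^2}$ converges for $|z|<1$, so $\dim M_n$ grows subexponentially. Given $r$ and $\delta>0$, we can thus choose $n$ with
$$\dim M_{n+r}<(1+\delta)\dim M_n .$$

We now follow the extension argument of [1, Theorem 2.5]; see also [3, §1]. Poincaré–Birkhoff–Witt straightening does not increase total length. Hence
$$(\Bbbk+\mathfrak L_r)M_n\subseteq M_{n+r}D$$
for some finite-dimensional $D\le U(\mathfrak K)$ containing $1$. The space $D$ lies in the enveloping algebra of a finite-dimensional Lie algebra, so $\dim D^k$ grows polynomially. Some $E=D^k$ therefore satisfies $\dim DE<(1+\delta)\dim E$. By the Poincaré–Birkhoff–Witt theorem, $\dim M_nE=\dim M_n\dim E$. It follows that
$$\dim(\Bbbk+\mathfrak L_r)M_nE\le\dim M_{n+r}\,\dim DE<(1+\delta)^2\dim M_nE .$$
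So $\mathfrak L$ is amenable, and so is its quotient $\mathfrak S$.

**The algebra $\mathfrak S$ is not in $\mathsf{SL}$.** Consider the class of Lie algebras having no subquotient isomorphic to $\mathfrak S$. It contains all Lie algebras locally of subexponential growth, and it is closed under subalgebras and quotients. It is closed under extensions because $\mathfrak S$ is simple, and under directed unions because $\mathfrak S$ is finitely generated. So it contains $\mathsf{SL}$, and $\mathfrak S\in\mathsf{AL}\setminus\mathsf{SL}$. ∎
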